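\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\g}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bt}{\mathbf t}
\newcommand{\no}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{Trace maps and the local ODE/IM correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bazhanov, Lukyanov and Zamolodchikov conjectured that the eigenvectors of the quantum KdV hierarchy correspond to Schr\"odinger operators with monster potentials. We prove this correspondence for all local integrals of motion, at every level and for generic highest weight, allowing poles of the potential to coincide. The proof uses a trace map on Lie algebra cochains with values in the free $bc$ system. As an application, we prove the conjecture of van Ittersum and Ruzza that the eigenvalues of the Buryak--Rossi hierarchy are shifted symmetric functions.
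\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Virasoro algebra has commuting local integrals of motion $I_1,I_3,I_5,\dots$, which quantize the KdV hierarchy \cite{BLZ1,FF1}. The ODE/IM correspondence \cite{DT,BLZ2} predicts that their eigenvalues on a highest weight vector are the WKB coefficients of an anharmonic oscillator. In \cite{BLZ3}, Bazhanov, Lukyanov and Zamolodchikov extended the prediction to all eigenvectors by adding apparent singularities to the potential. Feigin and Frenkel \cite{FF2} interpreted it as an affine form of Langlands duality.

In this paper we prove the prediction for the operators $I_{2k-1}$.

\subsection{Monster potentials}
Fix $\alpha\in\C\setminus\mathbb Q_{\le0}$. For $\nu\in\C$ put
\begin{equation}\label{par}
\gamma=2\alpha+2,\qquad c=1-\frac{6\alpha^2}{\alpha+1},\qquad
\Delta=\frac{\nu^2-\alpha^2}{2\gamma},\qquad P=\frac{\nu}{\sqrt\gamma}.
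\end{equation}
The Fock module $\F_P$ of the Virasoro algebra has central charge $c$ and highest weight $\Delta$. Its level $N$ subspace has dimension $p(N)$, the number of partitions of $N$. For all but finitely many $\nu$ this subspace agrees with that of the Verma module.

For $\tau(z)=\prod_{i=1}^N(z-z_i)$ with all $z_i\ne0$, set
\[
U_\tau(x)=x^{2\alpha}+\frac{\nu^2-1/4}{x^2}-2\pa_x^2\log\tau(x^{\gamma}).
\]
This is a \emph{monster potential of level $N$} if, for every $E$, all solutions of $-\psi''+U_\tau\psi=E\psi$ are meromorphic on the universal cover of $\C^\times$. For distinct $z_i$ this condition is the algebraic system of \cite{BLZ3}. The normalized WKB coefficients $\I_{2k-1}(\tau)$ are polynomials in $\nu$ and the $z_i$; see Definition \ref{wkb}.

\subsection{Trace maps and main results}
In \cite{GL}, the trace of a free field theory on an elliptic curve is realized as a chain map, and is then extended to the cochains of a Lie algebra of inner derivations. Its values can therefore be computed from cohomology. We define a similar chain map for the abelian Lie algebra of integrals of motion, and we decompose the trace along their joint eigenlines. For the Schr\"odinger operator we use a formal one-dimensional index theorem. The two computations end in the same equation; see Table \ref{tab}.

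\begin{table}[h]
\centering
\begin{tabular}{|c|c|}
\hline
Quantum KdV & Schr\"odinger operator\\ \hline\hline
free $bc$ system at $P=\infty$ & harmonic oscillator at $\nu=\infty$\\ \hline
Schur function $s_\lambda$ & Hermite Wronskian of $\lambda$\\ \hline
trace on Lie algebra cochains & formal heat trace\\ \hline
eigenvalue of $I_{2k-1}$ & $\I_{2k-1}(\tau)$\\ \hline
\end{tabular}
\caption{The two sides at large momentum.}\label{tab}
\end{table}

\begin{thm}\label{main}
\textup{(1)} Fix $\alpha$ and $N$. For all but finitely many $\nu$ there are exactly $p(N)$ monster potentials of level $N$. The level $N$ subspace of $\F_P$ has a basis $\{w_\tau\}$, indexed by these potentials, such that
\[
\boxed{I_{2k-1}\,w_\tau=\I_{2k-1}(\tau)\,w_\tau\qquad\text{for all }k\ge1.}
\]

\textup{(2)} The eigenvalues of any graded local commuting deformation of the free fermion hierarchy solve a system of formal Bethe equations. At each order they are homogeneous shifted symmetric functions.

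\textup{(3)} For quantum KdV at large $P$, this system is the single equation \eqref{Geq}, with the explicit series $G$ of \eqref{G}.
\end{thm}

Part (2) is Theorem \ref{bethe}. Parts (1) and (3) are proved in Section \ref{final}. We do not prove the nonlocal part of the conjecture of \cite{BLZ3}, which concerns $Q$-operators. Nor do we prove that the roots $z_i$ are generically distinct for every eigenvector.

The closest earlier work is that of Conti and Masoero. In \cite{CM1} they found that at large $\nu$ the poles condense on the roots of Hermite Wronskians, and obtained the count $p(N)$ up to some technical points. Section \ref{large} follows their picture. In \cite{CM2} they studied the Bethe equations of the $Q$-functions, whose Wiener--Hopf analysis goes back to \cite{BLZ1}. Frenkel and Hernandez \cite{FH} showed that both sides obey common functional relations. The identity in (1) has been checked in many cases with small $k$ and $N$, and both sides are explicit at the free fermion point $c=-2$. We know of no earlier proof for general $c$ and all $k$. For the hierarchy of Buryak and Rossi \cite{BR}, shifted symmetry was known at order zero by Dubrovin \cite{Du}, and at order one by van Ittersum and Ruzza \cite{IR2}, who conjectured it at all orders.

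Several tools in Section \ref{cft} come from physics. The product of cochains is that of Lian and Zuckerman \cite{LZ}. The factorization of its trace and the resulting Burgers equation are those of the $T\bar T$ deformations \cite{Za,SZ,CNST}. Boost and bilocal deformations appear in \cite{BBL}, and their relation to the Bethe ansatz is developed in \cite{DDY}.

\subsection{Plan of the paper}
Section \ref{back} defines both sides. Section \ref{cft} derives Bethe equations from the trace map, and shows that a scale invariant Bethe system is determined by $I_1$ and $I_3$ at levels $0$ and $1$. Section \ref{ode} shows that monster potentials also give a scale invariant Bethe system, and compares the two. Section \ref{app} contains the application. Two lemmas are proved in the Appendix.

\subsection{Conventions}
\begin{itemize}
\item $(s)_j=\Gamma(s+j)/\Gamma(s)$ for $j\in\mathbb Z$, and $[s]_j=s(s-1)\cdots(s-j+1)$.
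\item $f_k(x)=x^{k-1}/(k-1)!$ for $k\ge1$. The letter $\omega$ denotes a parameter with $\omega^2=0$.
\item For a sequence $Q=(Q_0=1,Q_1,Q_2,\dots)$ we write
\[
Q[f]=\sum_{j\ge1}f^{(j-1)}(0)\,Q_j,\qquad Q^\mu_j=\sum_{i=0}^j\frac{\mu^i}{i!}Q_{j-i}.
\]
The variable $Q_j$ has weight $j$, and $\C[[Q]]$ is completed by weight.
\end{itemize}

\section{Integrals of motion and WKB coefficients}\label{back}

\subsection{The free $bc$ system}
Let $\V=\C[v,\pa v,\dots]$ be the Heisenberg vertex algebra, with $v_{(1)}v=1$ and with $\pa^iv$ of weight $i+1$. The kernel of $\pa$ is $\C$, and a product $a_{(0)}b$ has no component of weight $0$. Let $\g=\V/\pa\V$, with bracket $[\int a,\int b]=\int a_{(0)}b$.

Let $\F_\chi$ be the Fock module of charge $\chi$. We write its fields on the cylinder, $a(w)=\sum_na[n]e^{-nw}$, as in \cite{Zhu}. Then
\[
(\pa a)[n]=-n\,a[n],\qquad [a[0],b[n]]=(a_{(0)}b)[n],\qquad \pa_\chi a[0]=(v_{(1)}a)[0].
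\]
Matrix coefficients of $a(w)b(0)$ continue meromorphically to $w=0$, where their constant Laurent coefficient is given by $\no{ab}(0)$. The class $\int a$ acts by $a[0]$.

By the boson--fermion correspondence, $\V$ is the charge zero part of the $bc$ system generated by $\psi,\psi^*$. Thus $\V=\bigoplus_{r\geq0}\V^{(r)}$, where $\V^{(r)}$ is spanned by monomials with $r$ fermions of each kind. Record $\pa$ on the $i$-th $\psi$ by $x_i$, and $-\pa$ on the $i$-th $\psi^*$ by $y_i$. Then $\V^{(r)}$ becomes the space of polynomials that are skew in $x_1,\dots,x_r$ and in $y_1,\dots,y_r$.

For $f(x_1)\in\V^{(1)}$, the derivation $f_{(0)}$ is multiplication by $\sum_i(f(x_i)-f(y_i))$. Put $\delta_j=\sum_i(x_i^j-y_i^j)$, so that $\pa=\delta_1$. On the Schur function $s_\lambda\in\F_\chi$, the class $\int f$ has eigenvalue $Q[f]$, where
\[
\sum_{j\ge0}Q_j(\lambda,\chi)z^{j-1}=e^{\chi z}\sum_{i\ge1}e^{(\lambda_i-i+1/2)z}.
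\]
The functions $Q_1=\chi,Q_2,\dots$ are algebraically independent and separate partitions. Polynomials in them are called \emph{shifted symmetric} \cite{BO}.

Let $b_k\in\V^{(1)}$ correspond to $f_k(x_1)$. It has weight $k$, and equals $v^k/k!$ plus terms with derivatives. For $r\ge2$ the element $\delta_2$ is nonzero in the domain $\C[x,y]/(\delta_1)$. Hence
\begin{equation}\label{cent}
\text{the centralizer of }\textstyle\int b_3\text{ in }\g\text{ is spanned by }1\text{ and the }\int b_k.
\end{equation}

\subsection{Quantum KdV at large momentum}
\begin{defn}
A \emph{graded hierarchy} is a sequence of commuting elements $H_k=\int h_k$ of $\g[[\ep]]$, $k\ge1$, with $h_1=v$ and $h_k=b_k+\sum_{n\ge1}\ep^nh_{k,n}$, where $h_{k,n}$ has weight $k+n$.
\end{defn}

The vector $\mathsf T=v^2/2+\rho\,\pa v$ is conformal, with $c=1-12\rho^2$. Feigin and Frenkel \cite{FF1} proved that, for generic $c$, the Virasoro vertex algebra contains elements $\mathsf T_{2k}=\no{\mathsf T^k}+\cdots$ of weight $2k$ whose integrals commute. The omitted terms contain derivatives. By definition $I_{2k-1}=\int\mathsf T_{2k}$.

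\begin{lem}\label{kdv}
There is a graded hierarchy such that, for $\ep=1/P$, the operator $I_{2k-1}$ on $\F_P$ equals
\[
(P^2/2)^k\Big(1+\sum_{l\ge1}[2k]_l\,\ep^lH_l\Big)\quad\text{on }\F_0.
\]
It satisfies $(\ep^2\pa_\ep+v_{(1)})H_k=H_{k-1}$, with $H_0=1$. The coefficient of $\ep^n$ in $H_k$ is a polynomial in $\rho^2$ of degree at most $n$. In particular $I_{2k-1}$ is defined for every $c$.
\end{lem}
\begin{proof}
Work over $\C(\rho)$, in the weight completion of $\g$. The \emph{symbol} of an element is obtained by setting all derivatives of $v$ to zero. Let $Y_k$ be the image of $2^kI_{2k-1}$ under the automorphism $v\mapsto1+v$, and let $Y_0=1$. The symbol of $Y_k$ is $(1+v)^{2k}$. A linear combination of $Y_0,Y_1,Y_2$ and the central element $\int v$ is
\begin{equation}\label{Hhat}
\widehat H=\int\Big(\frac{v^3}6+\frac{v^4}{24}+\frac{2\rho^2-1}{12}(\pa v)^2\Big),
\end{equation}
whose lowest component is $\int b_3$. By \eqref{cent}, the symbol map is injective on the centralizer of $\widehat H$ and preserves the lowest weight. The $(1+v)^{2k}$ span a dense subspace of the power series ring. So the closed span of the $Y_k$ contains a unique element $H_k=\int b_k+\cdots$ with symbol $v^k/k!$. Injectivity gives $H_1=\int v$ and $Y_k=\sum_l[2k]_lH_l$.

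The weight operator plus $v_{(1)}$ acts on $Y_k$ by $2k$, and on symbols by $(1+v)\pa_v$. It therefore sends $H_k$ to $kH_k+H_{k-1}$. Inserting $\ep$ according to weight gives the first two claims. Finally, $\operatorname{ad}\int b_3$ is injective on elements of symbol zero. Thus $[\widehat H,H_k]=0$ determines each component of $H_k$ from the previous one, by a map of degree at most one in $\rho^2$.
\end{proof}

\subsection{WKB coefficients}
The formal diagonal heat kernel of $-\pa^2+U$ is
\[
K(U;T)=\frac{e^{-TU}}{\sqrt{4\pi T}}\sum_{n\ge0}T^n\kappa_n(TU',TU'',\dots)
=\frac{e^{-TU}}{\sqrt{4\pi T}}\Big(1-\frac{T^2U''}6+\frac{T^3U'^2}{12}+\cdots\Big).
\]
Every monomial of the polynomial $\kappa_n$ contains $2n$ derivatives. We use three standard identities.
\begin{itemize}
\item[(H1)] The variational derivative of $K$ with respect to $U$ is $-TK$.
\item[(H2)] $K'''=4(U+\pa_T)K'+2U'K$.
\item[(H3)] $(\pa-2S)K(S^2+S')=-(\pa+2S)K(S^2-S')$.
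\end{itemize}
The last is the diagonal of $De^{-TD^*D}=e^{-TDD^*}D$ for $D=\pa-S$.

Put $t=T/x^2$ and $B=Tx^{2\alpha}$, so that $z=x^\gamma=B/t$. Expanding at $z=\infty$ gives
\[
xK(U_\tau;T)=(4\pi t)^{-1/2}e^{-B}\sum_{k\ge0}t^kK_k(B),\qquad K_k\in\C[B^{\pm1}].
\]

\begin{defn}\label{wkb}
$\I_{2k-1}(\tau)$ is obtained from $(-1)^kk!\,(2\gamma)^{-k}K_k(B)$ by the substitution $B^j\mapsto\big(\frac{1-2k}{2\alpha}\big)_j$.
\end{defn}

The substitution is termwise integration over $x$. Up to a factor depending only on $k$ and $\alpha$, the result is the coefficient of $T^{(2k-1)(\alpha+1)/2\alpha}$ in the formal heat trace. By Laplace transform, it is the coefficient of $(-E)^{(1-2k)(\alpha+1)/2\alpha}$ in the WKB series for the logarithm of the spectral determinant. The factor is chosen so that $\I_{2k-1}(1)=\Delta^k+\cdots$.

\begin{exa}\label{low}
Let $L=\nu^2-\frac14+2\gamma N$. Then $x^2U_\tau=z+L+2\gamma(\gamma+1)z^{-1}\sum z_i+\cdots$, and the displayed terms of $K$ give
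\[
\I_1=\Delta+N-\frac c{24},\qquad
4\gamma^2\I_3=L^2-(\alpha+\tfrac12)L+8\alpha\gamma\sum z_i+\mathrm{const}(\alpha).
\]
For $N=1$ the monodromy condition is $z_1=2\gamma\Delta/\alpha$. So in passing from level $0$ to level $1$, $\I_1$ increases by $1$ and $\I_3$ by $6\Delta+(10-c)/12$. The same holds for the operators \cite{BLZ1}
\[
I_1=L_0-\frac c{24},\qquad I_3=2\sum_{n\ge1}L_{-n}L_n+L_0^2-\frac{c+2}{12}L_0+\mathrm{const}.
\]
\end{exa}

\section{The trace map and Bethe equations}\label{cft}

\subsection{The trace map on Lie algebra cochains}
We need hierarchies that also depend on square-zero parameters $\omega_1,\dots,\omega_r$. A \emph{family} is a sequence $h_k\in\V[[\ep]][\omega_1,\dots,\omega_r]$ reducing to $b_k$, such that the $H_k=\int h_k$ commute, $H_1=\int v$, and $h_k$ has only components of weight $\ge2$ when $k\ge2$.

The derivations $D_0=\pa$ and $D_k=h_{k(0)}$ commute. For $a\ge1$ and $k\geq0$, define the \emph{current} $j_{ak}$, without component of weight $0$, by
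\[
D_kh_a=\pa j_{ak}.
\]
Thus $j_{a0}=h_a$. We have $D_kj_{al}=D_lj_{ak}$, since the difference is killed by $\pa$ and has no component of weight $0$. So $j_a$ is a $1$-cocycle, with values in $\V$, of the abelian Lie algebra with generators $D_k$. The product of $j_a$ and $j_b$ is the $2$-cocycle $\no{j_{ak}j_{bl}}-\no{j_{al}j_{bk}}$. Its $(0,k)$ component is
\[
\Omega^{ab}_k=\no{h_aj_{bk}}-\no{j_{ak}h_b}.
\]
It follows that $X_k=\int\Omega^{ab}_k$ satisfies the cocycle condition
\begin{equation}\label{coc}
[H_k,X_l]=[H_l,X_k].
\end{equation}

Treat $\chi$ as a formal variable. When all parameters vanish, the $H_k$ have simple joint spectrum on each level of $\F_\chi$. By Hensel's lemma the projector onto $s_\lambda$ lifts to a rank one projector $\pi_\lambda$ commuting with all $H_k$. The \emph{trace map} is
\[
\boxed{\tr_\lambda(a)=\operatorname{Tr}(\pi_\lambda\,a[0]).}
\]
Up to normalization, $\sum_\lambda q^{|\lambda|}\tr_\lambda$ is the one-point trace on the elliptic curve. Each $\tr_\lambda$ kills the images of all $D_k$, so it is a chain map to cochains with trivial coefficients. The eigenvalue of $H_k$ is $E_k=\tr_\lambda h_k$, and its first variation is the trace of the variation of $h_k$. Put $J_{ak}=\tr_\lambda j_{ak}$. Skew-symmetry of $h_{k(0)}v$ gives $J_{1k}=\tr_\lambda(v_{(1)}h_k)=\pa_\chi E_k$ for $k\ge2$.

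\begin{lem}\label{fact}
$\tr_\lambda\Omega_k^{ab}=E_aJ_{bk}-J_{ak}E_b$.
\end{lem}
\begin{proof}
The trace of $\pi_\lambda[H_k,h_a[n]h_b[-n]]$ vanishes. For $n\ne0$ this says that $h_a[n]j_{bk}[-n]-j_{ak}[n]h_b[-n]$ has zero trace against $\pi_\lambda$. Hence
\[
\operatorname{Tr}\pi_\lambda\big(h_a(w)j_{bk}(0)-j_{ak}(w)h_b(0)\big)=E_aJ_{bk}-J_{ak}E_b
\]
for all $w$. Take the constant Laurent coefficient at $w=0$.
\end{proof}

\subsection{Cohomology and the flow equation}
\begin{lem}\label{coh}
For the free hierarchy $h_k=b_k$, every solution $(X_k)_{k\ge2}$ of \eqref{coc} is the sum of a coboundary $[g,H_k]$ with $g\in\g$, a finite combination of the $\int\Omega_k^{ab}$, and a sequence in the span of $1$ and the $H_l$.
\end{lem}
\begin{proof}
By \eqref{cent} and \eqref{coc}, it suffices to remove the components of $X_3$ with $r\ge2$.

For $r\ge3$ the sequence $\delta_1,\delta_2,\delta_3$ is regular, since $\delta_1,\dots,\delta_r,y_1,\dots,y_r$ is a homogeneous system of parameters. Equation \eqref{coc} for $(k,l)=(3,4)$ gives $\delta_3X_3\in(\delta_1,\delta_2)$. So $X_3\in(\delta_1,\delta_2)$, with coefficients that we may take skew. A coboundary removes this component.

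For $r=2$ we have $\delta_2=2(x_1-y_1)(x_1-y_2)$ modulo $\delta_1$. By skewness, $X_3$ is divisible by $\delta_2$ if it vanishes at $(y_1,y_2)=(x_1,x_2)$. Its restriction to this locus is symmetric and divisible by $(x_1-x_2)^2$. The current $j_{a3}$ is $f_a(x_1)(x_1+y_1)/2$. So the restriction of $\Omega^{ab}_3$ is a fixed nonzero multiple of
\[
(x_1-x_2)\big(f_a(x_1)f_b(x_2)-f_b(x_1)f_a(x_2)\big).
\]
These polynomials span all the possible restrictions.
\end{proof}

\begin{prop}\label{flow}
After a change of basis $H_k\mapsto H_k+\sum_{l>k}M_{kl}\ep^{l-k}H_l$ for $k\ge2$, any graded hierarchy satisfies
\begin{equation}\label{floweq}
\pa_\ep H_k=[g,H_k]+\sum_{a+b\ge3}\theta^{ab}\int\Omega^{ab}_k,\qquad g\in\g[[\ep]],\quad\theta^{ab}\in\C\,\ep^{a+b-3}.
\end{equation}
\end{prop}
\begin{proof}
The sequence $\pa_\ep H_k$ solves \eqref{coc}. Each of the three kinds of cocycles in Lemma \ref{coh} lifts to the deformed hierarchy. Decompose modulo $\ep$, subtract the lifts, divide by $\ep$, and repeat. Every step can be taken homogeneous, with $\ep$ of weight $-1$. We obtain \eqref{floweq} with an extra term $\sum_{l>k}m_{kl}\ep^{l-k-1}H_l$. A change of basis that solves a linear differential equation removes this term. The remaining terms keep their form, because $\Omega^{ab}_k$ is linear in each index.
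\end{proof}

To close the equations, we realize $J_{mk}$ as the variation of an eigenvalue.

\begin{lem}\label{boost}
Let $(h_k)$ be a family, let $m\ge2$, and let $\omega$ be a new parameter. Then
\[
\hat h_k=h_k+\omega(h_{m(1)}h_k-j_{km})
\]
is a family, called the \emph{boost} by $m$, and $\int\hat h_k=H_k+\omega\int j_{mk}$. If $(h_k)$ satisfies \eqref{floweq}, then so does $(\hat h_k)$, with another $g$ and the same $\theta^{ab}$.
\end{lem}
\begin{proof}
See Appendix \ref{A1}.
\end{proof}

\subsection{Bethe equations}
\begin{defn}
A \emph{Bethe datum} consists of an upper unitriangular complex matrix $(M_{kl})_{k,l\ge1}$ and series $z_l\in p\,\C[[p]]$, $l\ge1$. Its \emph{Bethe equations}, for unknowns $\mu$ and $E_k$, are
\begin{equation}\label{BE}
E_1=Q_1,\qquad \sum_{l\ge k}M_{kl}E_l=Q^\mu[f_k\circ Z^{-1}]\quad(k\ge1),\qquad Z(p)=p+\sum_lE_lz_l(p).
\end{equation}
\end{defn}

Let $F^\bullet$ be a complete decreasing filtration of a commutative algebra, and let $Q_j\in F^j$. Then \eqref{BE} has a unique solution with $E_k\in F^k$. Indeed, the equation for $k=1$ gives $\mu=\sum_{l>1}M_{1l}E_l$, and the other equations determine the $E_k$ modulo $F^{k+n+1}$ from the $E_l$ modulo $F^{l+n}$. In particular there is a universal solution $E_k(Q)=Q_k+\cdots\in\C[[Q]]$.

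\begin{thm}\label{bethe}
For every graded hierarchy there is a Bethe datum such that the eigenvalue of $\ep^kH_k$ indexed by $\lambda$ is $E_k(Q)$, evaluated at $Q_j=\ep^jQ_j(\lambda,\chi)$. In particular, the coefficient of $\ep^n$ in the eigenvalue of $H_k$ is shifted symmetric of weight $k+n$.
\end{thm}
\begin{proof}
Use the basis of Proposition \ref{flow}, and put $\vartheta^{ab}=\theta^{ab}-\theta^{ba}$. Apply $\tr_\lambda$ to \eqref{floweq}. By Lemmas \ref{fact} and \ref{boost}, every iterated boost by $m_1,\dots,m_r$ satisfies
\begin{equation}\label{sys}
\pa_\ep E_k=\sum_{a,b}\vartheta^{ab}E_aJ_{bk}\qquad(k\ge2).
\end{equation}
Here $E_1=\chi$ and $J_{1k}=\pa_\chi E_k$. For $b\ge2$, $J_{bk}$ is the variation of $E_k$ under one more boost, by $b$. By induction on the order in $\ep$, the system \eqref{sys} determines the eigenvalues of all iterated boosts from their values at $\ep=0$.

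At $\ep=0$ all these families lie in $\V^{(1)}$. If $H_k=\int\phi_k(x_1)$, then the boost by $m$ adds $\omega\phi_m\phi_k'$ to $\phi_k$. Let $Z_t(p)=p-\sum_{m\ge2}t_mf_m(p)$. The functions $\phi_k=f_k\circ Z_t^{-1}$ satisfy $\pa_{t_m}\phi_k=\phi_m\phi_k'$. So the initial eigenvalues are $Q[f_k\circ Z_t^{-1}]$, with $t_m=\sum_{m_i=m}\omega_i$.

Write $t_1=\chi$. Let $\mathbf E_k(t;\ep)$, $k\geq2$, be the formal solution of
\[
\pa_\ep\mathbf E_k=\sum_{a,b}\vartheta^{ab}\,\mathbf E_a\,\pa_{t_b}\mathbf E_k,\qquad
\mathbf E_1=t_1,\qquad \mathbf E_k(t;0)=Q(\lambda,t_1)[f_k\circ Z_t^{-1}].
\]
Its specializations solve \eqref{sys}, so $E_k=\mathbf E_k(\chi,0,0,\dots;\ep)$.

Consider the characteristic $dt_b/d\ep'=-\sum_a\vartheta^{ab}(\ep')\mathbf E_a$ that reaches $(\chi,0,\dots)$ at time $\ep'=\ep$. Along it $\mathbf E_a$ is constant for $a\ge2$, and $\mathbf E_1=t_1$. The characteristic equation is therefore linear, and it integrates to
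\[
t_b(0)-t_b(\ep)=\sum_{a\ge1,\ a+b\ge3}n_{ba}\,\ep^{a+b-2}E_a.
\]
The constants $n_{ba}$ depend only on $\vartheta$. After rescaling by weight, the identity $E_k=\mathbf E_k(t(0);0)$ is \eqref{BE}. The $n_{1a}$ supply the first row of $M$, the other $n_{ba}$ supply the $z_l$, and the change of basis supplies the remaining rows.
\end{proof}

\subsection{Scale invariant Bethe equations}
Collect the eigenvalues in the series
\[
R(\sigma)=1+\sum_{k\ge1}[\sigma+1]_kE_k.
\]
Let $\mathsf W$ be the weight operator on $\C[[Q]]$, and let $\mathsf d$ be the derivation $Q_j\mapsto Q_{j-1}$. A datum is \emph{scale invariant} if its universal solution satisfies $(\mathsf W+\mathsf d)R=(\sigma+1)R$. Equivalently,
\begin{equation}\label{scale}
(\mathsf W-k+\mathsf d)E_k=E_{k-1},\qquad E_0=1.
\end{equation}
By Lemma \ref{kdv}, the datum of quantum KdV is scale invariant, and $I_{2k-1}$ has eigenvalue $(P^2/2)^kR(2k-1)$.

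We now construct scale invariant data. Let $\bt(X)$ be a power series with $\bt(0)\in F^1$ and $\bt'(0)$ invertible. Repeated integration by parts gives a primitive $\phi(X)$ of $e^{\sigma\bt(X)}$, equal to $e^{\sigma\bt(X)}$ times a series in $\sigma^{-1}$. Put
\[
\mathcal S_Q(\bt)=\sum_{j\ge0}Q_j\phi^{(j)}(0).
\]
This is the Euler--Maclaurin form of $\sum_ie^{\sigma\bt(\chi+\lambda_i-i+1/2)}$. It satisfies $\mathcal S_Q(\bt(\,\cdot+\mu))=\mathcal S_{Q^\mu}(\bt)$.

\begin{prop}\label{Gsys}
Let $G\in1+\sigma^{-1}\C[[\sigma^{-1}]]$. There is a scale invariant datum with the following property. A sequence $E_k\to0$ with $E_1=Q_1$ is its solution if and only if, for some $\bt$,
\begin{equation}\label{Geq}
\boxed{\mathcal S_Q(\bt)=\frac{G(\sigma)R(\sigma)}{\sigma+1}.}
\end{equation}
\end{prop}
\begin{proof}
Write $\bt(X)=\bt_1(X+\mu)$ with $\bt_1(0)=0$ and $\mu\in F^1$. Let $Y=\bt_1^{-1}$. Then
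\[
\mathcal S_Q(\bt)=\mathcal LY+Q^\mu[e^{\sigma\bt_1}],\qquad
\mathcal LY=\sum_{n\ge0}(-1)^nY^{(n+1)}(0)\,\sigma^{-n-1}.
\]
Define $Y_0(t)=t+\cdots$ by $\mathcal LY_0=G/(\sigma+1)$, and put $Z=Y\circ Y_0^{-1}$. The negative powers of $\sigma$ in \eqref{Geq} say that $Z=p+\sum E_lz_l$, where $\mathcal L(z_l\circ Y_0)$ is the negative part of $[\sigma]_{l-1}G$. The other powers express the $Q^\mu[f_k\circ\bt_1]$ as unitriangular combinations of the $E_l$. Since $Z^{-1}=Y_0\circ\bt_1$, this is \eqref{BE} for a datum that depends only on $G$. It also forces $E_k\in F^k$.

For scale invariance, give $\omega$ weight $1$ and put $r=1+\omega$. Suppose that $(\bt,R)$ solves \eqref{Geq} for the sequence $r^{-j}Q_j$. Then $\bt((X-\omega)/r)+\log r$ and $r^{\sigma+1}R$ solve it for $Q^\omega$. The new value of $E_1$ is $Q_1+\omega$, as required. By uniqueness $R(Q^\omega)=r^{\sigma+1}R(r^{-j}Q_j)$. Take the coefficient of $\omega$.
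\end{proof}

\begin{prop}\label{rigid}
A scale invariant datum is determined by the differences between $\lambda=(1)$ and $\lambda=\emptyset$ of the two series $R(1)$ and $R(3)$, evaluated at $Q_j=\ep^jQ_j(\lambda,0)$.
\end{prop}
\begin{proof}
Give $M_{kl}$ degree $l-k$, and give the coefficient of $p^i$ in $z_l$ degree $l+i-1$. The part of $E_k$ of weight $k+n$ is a polynomial of degree $n$ in the datum.

Suppose that two data have the same differences and agree in degrees less than $n$. Their solutions $E_k$ then agree below weight $k+n$. In that weight they differ by $d_1=0$ and, for $k\ge2$, by
\[
d_k=m_kQ_{k+n}+\sum_{i=0}^nc_i\,Q_{n+1-i}\,Q[x^if_k'].
\]
Up to sign, the $m_k$ and $c_i$ are the differences of the entries of degree $n$. Equation \eqref{scale} gives $\mathsf dd_k=d_{k-1}$.

A quadratic form of weight $w>2$ in $Q_0,Q_1,\dots$ that is killed by $\mathsf d$ is a multiple of $C_w=\sum_i(-1)^iQ_iQ_{w-i}$. This form is zero for odd $w$. For even $w$, its values at $(1)$ and $\emptyset$ differ by the coefficient of $z^{w-2}$ in $e^z+e^{-z}$, which is not zero.

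At $\chi=0$ we have $R(1)=1+2E_2$ and $R(3)=1+12E_2+24E_3+24E_4$. So $d_2$ and $d_3$ each take equal values at $(1)$ and $\emptyset$. Since $\mathsf dd_2=0$, we get $d_2=0$. Then $\mathsf dd_3=0$, and so $d_3=0$.

Put $\phi(x,y)=\sum_ic_ix^if_{n+1-i}(y)$. The terms of $d_2$ and $d_3$ that are quadratic in $Q_1,Q_2,\dots$ correspond to the symmetrizations of $\phi$ and $x\phi$. Thus $\phi$ is skew and $(x-y)\phi=0$. All $c_i$ therefore vanish. Now $\mathsf dd_k=d_{k-1}$ gives $m_k=m_2=0$, and the data agree in degree $n$.
\end{proof}

\section{Monster potentials and the index formula}\label{ode}

\subsection{Large momentum}\label{large}
Regard $\nu$ as a variable, and put $\ep=1/P=\gamma\delta^2$ and $\varrho=2\alpha\delta^2$. The algebraic closure $\Bbbk$ of $\C(\delta)$ consists of convergent Puiseux series. We use its $\delta$-adic absolute value. We need two known results.
\begin{itemize}
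\item \cite{DG} At a pole $a$ of $U$, all solutions are meromorphic for every $E$ if and only if $U=m(m+1)(x-a)^{-2}+\sum_{j\ge0}u_j(x-a)^j$, with $m\in\mathbb Z_{\ge1}$ and $u_1=u_3=\dots=u_{2m-1}=0$. Hence the monster potentials of level $N$ form a constructible set.
\item \cite{Ob} If $\pi$ is a polynomial and $\xi^2-2\pa^2\log\pi$ has trivial monodromy for all $E$, then $\pi$ is proportional to a Wronskian of Hermite polynomials.
\end{itemize}
A partition $\lambda$ with $r$ parts gives the degrees $n_i=\lambda_i+r-i$. The Wronskian of the corresponding Hermite polynomials has degree $|\lambda|$.

Set $x=x_*(1+\eta)$ with $x_*^\gamma=\nu^2/\alpha$, and set $\eta=\delta\xi$. Define the local potential $V$ by
\[
\delta^2x_*^2(-\pa_x^2+U_\tau)=\varrho^{-1}-\pa_\xi^2+V(\xi).
\]
If the roots of $\tau$ correspond to points with $|\xi_i|\le1$, and $\pi=\prod(\xi-\xi_i)$, then
\begin{equation}\label{loc}
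V=-2\pa_\xi^2\log\pi+\Pi(\pi).
\end{equation}
Here $\Pi(\pi)$ is a fixed element of $\xi^2(1+\delta\xi\,\C[[\delta\xi]])$, plus $\delta^2$ times a power series in $\delta\xi$ and the $\delta\xi_i$ that is symmetric in the $\xi_i$.

\begin{prop}\label{class}
For each partition $\lambda$ there is a monster potential $\tau_\lambda$ over $\Bbbk$, of level $|\lambda|$, with
\begin{equation}\label{crum}
V=V^\circ-2r-2\pa^2\log\operatorname{Wr}(\psi_{n_1},\dots,\psi_{n_r}).
\end{equation}
Here $V^\circ\in\xi^2+\delta\,\C[\xi][[\delta]]$, and the $\psi_n\in e^{-\xi^2/2}\C[\xi][[\delta]]$ are its perturbative eigenfunctions. Every monster potential over $\Bbbk$ is one of the $\tau_\lambda$.
\end{prop}
\begin{proof}
\emph{Step 1: all roots have $|\xi_i|\le1$.} For any $z_*\ne0$, write $z=z_*(1+\eta)^\gamma$. Let $\eta_i$, with multiplicities $m_i$, be the distinct roots with $|z_i/z_*-1|<1$. The condition $u_1=0$ reads
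\[
\sum_{j\ne i}\frac{4m_j}{(\eta_i-\eta_j)^3}
=2\alpha z_*(1+\eta_i)^{2\alpha-1}-2\nu^2(1+\eta_i)^{-3}+O(1).
\]
Take $z_*$ to be a root, multiply by $m_i$, and sum. The left side cancels, so $|\alpha z_*/\nu^2-1|<1$. We may therefore take $z_*=\nu^2/\alpha$ for all roots at once. The right side becomes $2\delta^{-4}\eta_i(1+o(1))+O(1)$.

Suppose that $|\eta_1|$ is maximal and exceeds $|\delta|$. Sum in the same way over the $i$ with $|\eta_i-\eta_1|<|\eta_1|$. The left side has absolute value at most $|\eta_1|^{-3}$. The right side has the larger absolute value $|\delta|^{-4}|\eta_1|$, a contradiction.

\emph{Step 2: uniqueness.} By Step 1, $\pi$ is holomorphic in a root $\varpi$ of $\delta$. The monodromy along any fixed loop that avoids the zeros of $\pi_0=\pi|_{\varpi=0}$ is trivial for small $\varpi$. So $\pi_0$ is a Hermite Wronskian.

Suppose that two solutions have the same $\pi_0$ and first differ by $\varpi^n\pi_1$. By \eqref{loc}, their potentials first differ by $\varpi^nu$, where $u=-2(\pi_1/\pi_0)''$ vanishes at infinity. Comparing their monodromies at order $\varpi^n$ shows that $V|_{\varpi=0}+\omega u$ has trivial monodromy. Lemma \ref{inf} gives $u=0$, so $\pi_1=0$.

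The constructible set is therefore finite. In particular, its points over formal Puiseux series are defined over $\Bbbk$.

\emph{Step 3: existence.} Start from any $V^\circ$. By Weierstrass preparation, the Wronskian in \eqref{crum} is $e^{-r\xi^2/2}\pi$ times a unit of $\C[\xi][[\delta]]$, with $\pi$ monic of degree $|\lambda|$. So \eqref{crum} equals $-2\pa^2\log\pi+\Pi'$, with $\Pi'\in\xi^2+\delta\,\C[\xi][[\delta]]$.

Add $\delta^nu$ to $V^\circ$, where $u$ is a polynomial of degree $d$, and work modulo $\delta^{n+1}$. Formula \eqref{crum} is a chain of Darboux transformations. By the Riccati equation, each logarithmic derivative in the chain changes by $\delta^nO(\xi^{d-1})$. Thus $\Pi'$ changes by $\delta^n(u+O(\xi^{d-2}))$, while $\Pi(\pi)$ does not change. We can therefore arrange $\Pi'=\Pi(\pi)$ order by order. At each root of $\pi$, the resulting potential is a Darboux transform of a regular one. So it satisfies the conditions of \cite{DG}.
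\end{proof}

\subsection{The index formula}
Let $\mathfrak m$ be the maximal ideal of $\C[[\xi^{-1},\delta\xi]]$. For $V\in\xi^2(1+\mathfrak m)$, the kernel $K(V;\beta)$ is $(4\pi\beta)^{-1/2}e^{-\beta\xi^2}$ times a series in $\xi^{-1}$ and $\delta\xi$, with coefficients polynomial in $\beta\xi^2$. Define two functionals termwise. The first is the residue $\Res$ at $\xi=0$. The second is given, for all $j\in\mathbb Z$, by
\[
\int\xi^{2j}e^{-\beta\xi^2}=\Gamma(j+\tfrac12)\beta^{-j-1/2},\qquad\int\xi^{2j+1}e^{-\beta\xi^2}=0.
\]
Both kill $\xi$-derivatives and commute with $\pa_\beta$. Put $\Theta(V)=\int K(V;\beta)$.

\begin{prop}\label{index}
Let $V$ be the local potential of $\tau_\lambda$, expanded at $\xi=\infty$. Then $\Res K(V)=0$ and
\[
\Theta(V)=\sum_xe^{-\beta\mathbf e(x)}.
\]
The sum runs over the half-integers $x$ not of the form $\lambda_i-i+\frac12$, and is expanded in $\delta$ and then in $\beta$. The function $\mathbf e$ satisfies $\mathbf e(x)=2x+O(\delta)$ and $\ep\,\mathbf e(x)\in\C[[\delta,\ep x]]$.
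\end{prop}
\begin{proof}
By \eqref{loc}, $V\in\xi^2(1+\mathfrak m)$. For any potential $\tilde V$ in this set and any $e\in\C[[\delta]]$, iteration shows that the solution $S=-\xi+\cdots$ of $S^2-S'=\tilde V-e$ lies in $-\xi(1+\mathfrak m)$. Going back along the Darboux chain, we see that all its potentials lie in $\xi^2(1+\mathfrak m)$.

We first treat $V^\circ$. Its residue vanishes, since no negative powers of $\xi$ occur. For a polynomial $f$ put $u_f=f'''-4(V^\circ-E)f'-2(V^\circ)'f$. By (H2), $\int u_fK=0$ if $E$ acts as $-\pa_\beta$. Likewise $\int_{\mathbb R}u_f\psi_n^2=0$ if $E$ is the eigenvalue $e_n$ of $\psi_n$.

Modulo $\delta$, the leading term of $u_{\xi^j}$ is $-4(j+1)\xi^{j+1}$. So, modulo the $u_f$, the series $\delta\pa_\delta V^\circ$ reduces to some $C(E)\in\delta\,\C[E][[\delta]]$. If $\xi,E,\delta$ have degrees $1,2,-1$, then $C$ has degree at most $2$. By (H1) and first order perturbation theory,
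\[
\delta\pa_\delta\Theta(V^\circ)=-\beta\,C(-\pa_\beta)\Theta(V^\circ),\qquad\delta\pa_\delta e_n=C(e_n).
\]
The second equation gives $e_n=2n+1+O(\delta)$ and $\ep e_n\in\C[[\delta,\ep n]]$. It also shows that $\sum_ne^{-\beta e_n}$ solves the first equation. At $\delta=0$ both solutions equal $1/(2\sinh\beta)$, by Mehler's formula. Hence $\Theta(V^\circ)=\sum_ne^{-\beta e_n}$.

Now consider a Darboux step from $S^2+S'+e$ to $S^2-S'+e$. By (H1) and (H3), the variation of $K(S^2+S')-K(S^2-S')$ with respect to $S$ is a total derivative. Deform $S$ linearly to $-\xi$. There the difference has residue $0$ and integral $1$. So the step preserves $\Res K$ and subtracts $e^{-\beta e}$ from $\Theta$. The claim follows, with $\mathbf e(n+\frac12-r)=e_n-2r$.
\end{proof}

\subsection{The Mellin transform}
\begin{prop}\label{mellin}
Let $G$ be defined by
\begin{equation}\label{G}
\log G=\sum_{n\text{ odd}}\frac{\mathrm B_{n+1}}{n(n+1)\sigma^{n}}
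\Big(2^n-1-(2\alpha)^n+\Big(\frac{2\alpha}{\alpha+1}\Big)^n\Big),
\end{equation}
where $n\geq1$ and the $\mathrm B_{n+1}$ are Bernoulli numbers. Let $R$ solve \eqref{Geq} for $Q_j=\ep^jQ_j(\lambda,0)$. Then $\I_{2k-1}(\tau_\lambda)=(P^2/2)^kR(2k-1)$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction.} Put $A=\nu^2t$ and $y=B/A-1/\alpha$. The roots of $\tau_\lambda$ lie at $y=O(\delta)$. Hence
\[
xK(U_{\tau_\lambda};T)=\nu\,(4\pi A)^{-1/2}e^{-A-B}\,\mathsf F,\qquad
\mathsf F\in1+\delta A\,\C[A,B,y^{-1}][[\delta]].
\]
Set $a=-(\sigma+1)/2$, $b=-\sigma/2\alpha$ and $s=a+b+\frac12$. On $\C[\sigma][A,B,y^{-1}]$ consider
\[
\nabla_A=A\pa_A+a-A,\qquad\nabla_B=B\pa_B+b-B.
\]
This ring is spanned over $\C[\sigma]$ by the $A^iB^j$ and the $A^iy^{-j}$. Work modulo the images of $\nabla_A$ and $\nabla_B$. The operator $\nabla_B$ reduces all poles to simple ones. Then $\nabla_A+\nabla_B$ lowers the power of $A$ in $A^iy^{-1}$. Finally $A^iB^j\equiv(a)_i(b)_j$. None of these steps divides by a function of $\sigma$. Thus
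\[
\mathsf F\equiv R(\sigma)+R_1(\sigma)y^{-1},\qquad R,R_1\in\C[\sigma][[\delta]].
\]
We show that this $R$ is the solution of \eqref{Geq}.

\emph{Step 2: the equation.} With $T=\delta^2x_*^2\beta$ and $\beta=\varrho\theta$, we have
\[
A=\frac{\alpha\theta}{\alpha+1}(1+\eta)^{-2},\qquad B=\frac{\theta}{\alpha+1}(1+\eta)^{2\alpha},\qquad
K(U_{\tau_\lambda};T)\,dx=e^{-\theta}K(V;\beta)\,d\xi.
\]
Given $f$, integrate $(4\pi A)^{-1/2}e^{-A-B}f\,d\eta/(1+\eta)$ by the formal Gaussian rule at $\eta=0$. Then replace $e^{-\theta}\theta^j$ by $(s)_j$. This defines $\Phi(f)\in\C((\sigma^{-1}))$. Define $\Phi_1(f)$ in the same way, using the residue at $\eta=0$ and the rule $e^{-\theta}\theta^{j-1/2}\mapsto(s-\frac12)_j$.

Integration by parts in $\eta$ and $\theta$ shows that both functionals kill the images of $\alpha\nabla_B-\nabla_A$ and $\nabla_A+\nabla_B$. We have $\Phi_1(1)=0$ and $\Phi_1(y^{-1})\ne0$. Proposition \ref{index} gives $\Phi_1(\mathsf F)=0$, so $R_1=0$.

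It follows that $\nu\Phi(1)R$ is the image of $\Theta(V)$ under $\beta^j\mapsto\varrho^j(s)_j$. This substitution sends $e^{-\beta E}$ to $(1+\varrho E)^{-s}$. By Euler's beta integral, it commutes with integration against $E^n\,dE$ over a half-line. So it may be applied to the Euler--Maclaurin formula for the sum in Proposition \ref{index}. The half-integers in that sum satisfy $\sum e^{zx}=-\sum_jQ_j(\lambda,0)z^{j-1}$. We obtain
\[
\mathcal S_Q(\bt)=-\sqrt\gamma\,\Phi(1)R,\qquad
\bt(\ep x)=\frac{\alpha+1}{2\alpha}\log\big(1+\varrho\,\mathbf e(x)\big).
\]
Here $\bt(0)\in\ep\,\C[[\delta]]$ and $\bt'(0)=1+O(\delta)$. This is \eqref{Geq} with $G=-\sqrt\gamma(\sigma+1)\Phi(1)$. The series $G$ depends only on $\alpha$, and setting $\delta=0$ shows that $G=1+O(\sigma^{-1})$.

For $\alpha>0$, $\Phi(1)$ is the asymptotic series of $\Gamma(a)\Gamma(b)/\Gamma(s)$ as $s\to+\infty$, up to a factor $C_1C_2^s$. Stirling's formula then gives \eqref{G}. The coefficients are rational in $\alpha$, so \eqref{G} holds for all $\alpha$.

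\emph{Step 3: special values.} Let $\sigma=2k-1$ with $k\ge0$, so that $a=-k$. Expand $e^{-A}f$ in powers of $A$, take $(-1)^kk!$ times the coefficient of $A^k$, and substitute $B^j\mapsto(b)_j$. This functional kills the images of $\nabla_A$ and $\nabla_B$, and sends $1$ to $1$. Applied to $\mathsf F$ it gives $R(-1)=1$, and $R(2k-1)=(2\gamma/\nu^2)^k\I_{2k-1}(\tau_\lambda)$ for $k\ge1$. In particular $R=1+\sum[\sigma+1]_kE_k$, with $E_k\to0$.

It remains to check that $E_1=Q_1=0$, which means $R(0)=1$. At $\sigma=0$ we have $b=0$, and may use the functional $B\mapsto0$, $A^i\mapsto(a)_i$. At $B=0$ only the potential $(\nu^2-\frac14)/x^2$ contributes. For it, (H2) gives
\[
e^{-A}\mathsf F|_{B=0}=\sum_{n\geq0}(\tfrac12-\nu)_n(\tfrac12+\nu)_n\frac{t^n}{n!}.
\]
For $a=-k$, the substitution $A^i\mapsto(a)_i$ therefore turns $\mathsf F|_{B=0}$ into $\nu^{2a}\Gamma(\nu+\frac12-a)/\Gamma(\nu+\frac12+a)$. Both are series in $1/\nu$ with coefficients polynomial in $a$, so they agree for all $a$. At $a=-\frac12$ the value is $1$.
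\end{proof}

\subsection{Proof of the main theorem}\label{final}
We now have two scale invariant Bethe data. The first comes from Lemma \ref{kdv} and Theorem \ref{bethe}, and computes the eigenvalues of the $I_{2k-1}$. The second comes from Propositions \ref{Gsys} and \ref{mellin}, and computes the $\I_{2k-1}(\tau_\lambda)$. By Example \ref{low} and Proposition \ref{rigid}, the two data are equal. This proves part (3) of Theorem \ref{main}. It also shows that the eigenvalue of $I_{2k-1}$ indexed by $\lambda$ is $\I_{2k-1}(\tau_\lambda)$, for every $k$.

The values $R(2k-1)$ determine $R$, and hence determine the leading terms $Q_k(\lambda,0)$ of the $E_k$. So distinct partitions have distinct joint eigenvalues, and the $\tau_\lambda$ are distinct. By Proposition \ref{class}, part (1) holds over $\Bbbk$.

For fixed $N$, the potentials and an eigenbasis are defined over a finite cover of the $\nu$-line. After removing finitely many values of $\nu$, they are regular, the potentials are distinct, and the vectors are independent. By constructibility, we may also assume that there are no further monster potentials. The eigenvalue identities then specialize for all $k$ at once. \qed

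\section{Application: the Buryak--Rossi hierarchy}\label{app}

Buryak and Rossi \cite{BR} quantized KdV with respect to its first Poisson structure. By the homogeneity theorem of \cite{IR1}, their Hamiltonians form a graded hierarchy, with
\begin{equation}\label{BReq}
H_3=\int\Big(\frac{v^3}6+\frac{\ep}{24}v\,\pa^2v\Big),\qquad v_{(1)}H_k=H_{k-1}.
\end{equation}
Our index $k$ exceeds theirs by $2$. These conditions determine the hierarchy. Indeed, \eqref{cent} determines $H_k$ up to adding $\sum_{n\geq1}m_{k,n}\ep^nH_{k+n}$, and the second condition forces $m_{k,n}=m_{1,n}=0$.

\begin{cor}
The conjecture of \cite{IR2} holds: the coefficient of $\ep^n$ in the eigenvalue $E_k$ of $H_k$ is shifted symmetric of weight $k+n$. With $Q_j=Q_j(\lambda,\chi)$, $E_0=1$ and $E_1=\chi$, the eigenvalues are determined by the existence of $\bt=X+O(\ep)$ such that
\[
\mathcal S_Q(\bt)=\exp\Big(\sum_{n\text{ odd}}\frac{\mathrm B_{n+1}}{n(n+1)}\frac{\ep^n}{\sigma^n}\Big)\sum_{k\ge0}E_k\sigma^{k-1}.
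\]
\end{cor}
\begin{proof}
The first claim is Theorem \ref{bethe}. For the second, replace $\ep$ by $\ep'=-\ep/2\alpha$ in Lemma \ref{kdv}, and let $\alpha\to\infty$. Since $\rho^2\sim\alpha/2$, the degree bound in that lemma shows that the limit exists. By \eqref{Hhat} and the differential relation in that lemma, it satisfies \eqref{BReq}. In \eqref{Geq}, replace $Q_j,E_k,\sigma,\bt(X)$ by $\ep'^jQ_j,\ep'^kE_k,\sigma/\ep',\ep'\bt(X/\ep')$. The equation then converges coefficientwise to the stated one. So do its Bethe datum and its solution.
\end{proof}

At first order this gives
\[
E_k=Q_k+\frac\ep{12}\Big(Q_2Q_{k-1}-(k-1)Q_1Q_k+\frac{(k+1)(k-2)}2Q_{k+1}\Big)+O(\ep^2),
\]
which recovers the theorem of \cite{IR2}.

\section{Appendix}

\subsection{Proof of Lemma \ref{boost}}\label{A1}
Let $\tilde\V=\V\otimes\C[\zeta]$, where $\C[\zeta]$ is the commutative vertex algebra with $\pa\zeta=1$. Comparing powers of $\zeta$ shows that the kernel of $\g\to\tilde\V/\pa\tilde\V$ is $\C$. The operator
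\[
\mathsf B=(\zeta h_m)_{(0)}=\zeta D_m+h_{m(1)}
\]
is a derivation, so $\varphi=1+\omega\mathsf B$ is an automorphism. Put $e_a=\zeta j_{am}$. Using $D_mj_{ak}=D_kj_{am}$, we find
\[
\varphi(h_a)-\omega\,\pa e_a=\hat h_a,\qquad
\varphi(j_{ak})-\omega D_ke_a=j_{ak}+\omega\,h_{m(1)}j_{ak}=:\hat\jmath_{ak}\quad(k\ge1).
\]
The first identity gives $\hat h_{k(0)}=\varphi D_k\varphi^{-1}$. Hence $\hat h_{k(0)}\hat h_a=\pa\hat\jmath_{ak}$. The operator $h_{m(1)}$ does not lower weight, so the weight conditions persist. Skew-symmetry gives $\int h_{m(1)}h_k=\int(j_{mk}+j_{km})$, and so $\hat H_k=H_k+\omega\int j_{mk}$. Thus $(\hat h_k)$ is a family, with currents $\hat\jmath_{ak}$.

Substitute these expressions into the definition of $\hat\Omega^{ab}_k$, and integrate by parts in $\tilde\V$. This gives
\[
\int\hat\Omega^{ab}_k=\varphi\int\Omega_k^{ab}-\omega\Big[H_k,\int\big(\no{h_ae_b}-\no{e_ah_b}\big)\Big],\qquad
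\no{h_ae_b}-\no{e_ah_b}=\zeta\Omega_m^{ab}-j_{am(0)}h_b.
\]
Equation \eqref{floweq} for $k=m$ implies
\[
\int\zeta\,\pa_\ep h_m\equiv-\mathsf Bg+\sum\theta^{ab}\int\zeta\Omega^{ab}_m
\]
modulo the image of $\g$. Now differentiate $\hat H_k=\varphi H_k$:
\[
\pa_\ep\hat H_k=[g+\omega\mathsf Bg,\hat H_k]+\sum\theta^{ab}\varphi\int\Omega_k^{ab}
+\omega\Big[\int\zeta\,\pa_\ep h_m,H_k\Big].
\]
The terms containing $\mathsf Bg$ cancel, and so do those containing $\zeta\Omega_m^{ab}$. What remains is \eqref{floweq} for $\hat H_k$, with $g$ replaced by $g+\omega g'$, where $g'$ is independent of $\zeta$ and $k$. This identity holds in $\g$ modulo constants. No term has a component of weight $0$, so it holds in $\g$. \qed

\subsection{Rigidity of the Hermite potentials}
\begin{lem}\label{inf}
Let $V$ be obtained from $\xi^2$ by Darboux transformations along Hermite functions. Let $u$ be a rational function that vanishes at infinity. If $V+\omega u$ has trivial monodromy for all $E$, then $u=0$.
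\end{lem}
\begin{proof}
Let $\psi+\omega\psi_1$ be a solution for $V+\omega u$. Then $(\psi\psi_1'-\psi'\psi_1)'=u\psi^2$, so $u\psi^2$ has no residues. Differentiating solutions with respect to $E$ shows that the same is true of $\psi^2$.

We use induction on the number of transformations. Let $V=\xi^2$, and suppose that $u$ has a pole of order $m$ at $a$. Choose $\psi(a)=1$, $\psi'(a)=k$ and $E=-k^2$. Then $\Res_au\psi^2$ is a nonzero polynomial in $k$, of degree $m-1$. This is impossible, so $u$ has no poles and $u=0$.

In general, let $\psi\in e^{\xi^2/2}\C(\xi)$ be the eigenfunction that undoes the last transformation. Then $\psi^{-1}$ is an eigenfunction of the preceding potential $V_-$. We claim that, for $\phi=\psi^{\pm1}$, there is no rational $f$ with $(f\phi^2)'=\phi^2$. Otherwise $\phi\int f$ would solve, up to sign, the equation satisfied by the $E$-derivative of a solution. It would then be single valued, so $f$ would have no finite residues. This contradicts $f\sim\pm1/2\xi$ at infinity.

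The elements of $e^{\xi^2}\C(\xi)$ without residues form a one-dimensional space modulo derivatives. By the claim, $\psi^2$ spans it. So $(u-e)\psi^2=(f\psi^2)'$ for a constant $e$ and a rational $f=O(1/\xi)$. The Darboux transformation with logarithmic derivative $\psi'/\psi+\omega f$ turns $V+\omega u$ into $V_-+\omega(u-2f')$. It preserves triviality of the monodromy for generic $E$, and hence for all $E$.

By induction $u=2f'$. The equation for $f$ now becomes $(f\psi^{-2})'=e\psi^{-2}$. The claim gives $e=0$. Hence $f=0$ and $u=0$.
\end{proof}

\end{document}
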